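\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\Om}{\Omega}
\newcommand{\RR}{{\mathbb{R}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\detp}{\det\nolimits_+}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

\begin{document}

\title{On the regularity theory of Monge's problem in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{49Q22, 35J60, 35B65, 52A41}
\keywords{Monge's problem, transport density, regularity, convex envelopes}

\begin{abstract}
We prove interior regularity in Monge's original mass transfer problem, with cost $|x-y|$, between two disjoint convex bodies in $\RR^3$. For positive $C^\alpha$ densities, the end points of the transport rays form a relatively closed set. Off this set the potential is $C^{2,\alpha}$, and the monotone optimal mapping is a homeomorphism which is $C^\alpha$ together with its inverse. There are no exceptional rays. The main step is a rigidity theorem for a nonlocal equation in the plane, which comes from a maximum principle for a dual pair of convex envelopes.
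\end{abstract}

\maketitle

\section{Introduction}

Regularity in optimal transportation, and more generally for generated Jacobian equations, rests on the convexity theory attached to the conditions A3s and A3w, which go back to \cite{MTW}. Loeper \cite{Lo} found their geometric meaning. Loeper and Trudinger \cite{LT} showed that the convexity theory, including its invariance under duality, needs only two derivatives of the generating function. All of this work retains the injectivity conditions A1, A1* and the nondegeneracy condition A2. These fail for the generating function with which the subject began,
\begin{equation}\label{g}
g(x,y,z)=-|x-y|-z,
\end{equation}
although the cost $|x-y|$ is the uniform limit of the costs $(\eps^2+|x-y|^2)^{1/2}$, which satisfy A3s \cite{MTW}. In this paper we prove regularity for \eqref{g} in the situation considered by Monge, where one body in space is moved to another, when the two bodies are convex.

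Let $\Om$ and $\Om^*$ be bounded convex domains in $\RR^3$ with disjoint closures. Let $f\in C^\alpha(\bar\Om)$ and $f^*\in C^\alpha(\bar\Om^*)$, $0<\alpha<1$, be positive functions with equal integrals, extended by zero outside $\Om$ and $\Om^*$. Monge's problem is to minimise
$$\int_\Om |Tx-x|\,f(x)\,dx$$
among mappings $T$ which push $f$ forward to $f^*$.

We use the following facts from the existence theory \cite{EG,CFM,TW,Am,FM}; see also Chapters 3 and 4 of \cite{Sa}. There is a \emph{potential} $u$ on $\RR^3$, with Lipschitz constant one, such that $T$ is optimal if and only if $u(Tx)-u(x)=|Tx-x|$ almost everywhere. A \emph{transport ray} is a segment $[x,y]$ which is maximal subject to
$$x\in\bar\Om,\qquad y\in\bar\Om^*,\qquad u(y)-u(x)=|y-x|.$$
Every point of $\bar\Om\cup\bar\Om^*$ lies on a ray. An interior point of a ray lies on no other ray, and $Du$ exists there and equals the direction of the ray. The set $\mathcal E$ of end points of rays has measure zero. Optimal mappings are not unique, but up to null sets exactly one of them preserves the order of points on each ray. This is the \emph{monotone} optimal mapping, and from now on $T$ denotes it. The \emph{transport density} $\sigma$ is defined by
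$$\int\zeta\,\sigma\,dx=\int_\Om f(x)\int_{[x,Tx]}\zeta\,d\mathcal H^1\,dx,\qquad \zeta\in C^0(\RR^3).$$

Our main result, in which $T$ and $\sigma$ may be modified on null sets, is the following.

\begin{theorem}\label{main}
Under the above hypotheses:
\begin{itemize}
\item[(i)] the sets $\Om\setminus\mathcal E$ and $\Om^*\setminus\mathcal E$ are open, and $u$ is locally $C^{2,\alpha}$ in them;
\item[(ii)] $T$ is a homeomorphism of $\Om\setminus\mathcal E$ onto $\Om^*\setminus\mathcal E$, and both $T$ and $T^{-1}$ are locally $C^\alpha$;
\item[(iii)] $\sigma$ is continuous in $\Om\cup\Om^*$ and locally $C^\alpha$ in $(\Om\cup\Om^*)\setminus\mathcal E$. If both domains are strictly convex, then $\sigma$ is continuous in $\RR^3$.
\end{itemize}
\end{theorem}

We show at the end of Section \ref{local} that in (ii) the set $\mathcal E$ has to be removed, that the exponent $\alpha$ is best possible, and that $T$ can be discontinuous inside a ray if the densities are merely continuous.

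In the plane, the continuity of $T$ off $\mathcal E$ for disjoint convex domains was proved by Fragal\`a, Gelli and Pratelli \cite{FGP}. Further planar configurations were treated by Li, Santambrogio and Wang \cite{LSW2}. In \cite{LSW1} the latter authors bounded the eigenvalues of the Jacobian matrices of the optimal mappings for the A3s costs above, uniformly in $\eps$ and in any dimension, and they drew attention to the open problem of continuity in the limit. Examples limiting the possible regularity of $T$ and $\sigma$ are given in \cite{LSW1,CI,Dw}, and approximate continuity and differentiability properties of the rays are developed in \cite{NZ}. We know of no published continuity theorem for $T$ or $\sigma$ in more than two dimensions.

The difference between two and three dimensions is as follows. In the plane, the balance of mass along a ray determines the curvature of the level curves of $u$. In space it is one relation between two principal curvatures, that is, a fully nonlinear elliptic equation. This equation is nonlocal, because a ray stops where a global support property fails. It also degenerates for rays which barely enter the two bodies. Thus the planar estimates of Nirenberg \cite{Ni} do not apply to it.

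We derive the equation in Section \ref{rays} and its blow-up limit in Section \ref{blow}. The main new argument is in Section \ref{global}, where we show that every ray meeting $\Om$ has a quadratic blow-up. Section \ref{local} converts this into regularity by a perturbation argument.

\section{Transport rays}\label{rays}

If $x\in\bar\Om$, $y\in\bar\Om^*$ lie on a common ray, and so do $x'\in\bar\Om$, $y'\in\bar\Om^*$, then the Lipschitz bound for $u$ gives
\begin{equation}\label{mono}
|y-x|+|y'-x'|\le |y'-x|+|y-x'|.
\end{equation}
Also, any limit of rays is contained in a ray. Hence rays passing close to an interior point of a ray $R$ lie in a small neighbourhood of $R$. The problem is invariant under the \emph{duality} which exchanges $(\Om,f)$ with $(\Om^*,f^*)$ and replaces $u$ by $-u$, so each statement below has a dual, which we use freely. We write points of $\RR^3$ as $(s,t)\in\RR^2\times\RR$, call $t$ the height, and identify $s$ with $(s,0)$. Discs in $\RR^2$ are denoted by $B_r(z)$, and $B_r=B_r(0)$.

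\begin{lemma}\label{inner}
A ray meets $\Om$ if and only if it meets $\Om^*$.
\end{lemma}

\begin{proof}
Suppose that $R=\{0\}\times[a_0,b_0]$, directed upwards, meets $\Om$ but not $\Om^*$. Fix a nondegenerate interval $[t_1,t_2]\subset(a_0,b_0)$ with $\{0\}\times[t_1,t_2]\subset\Om$. Let $x=(\xi,t)\in B_r\times[t_1,t_2]$ and $y=(\eta,\tau)\in\bar\Om^*$ lie on a common ray. As $r\to0$, the distance from $y$ to $R\cap\bar\Om^*$ tends to zero uniformly. Applying \eqref{mono} with the end points of $R$, we get
$$\frac{|\eta-\xi|^2}{|y-x|+\tau-t}\le\frac{|\xi|^2}{2(b_0-t)}+\frac{|\eta|^2}{2(\tau-a_0)}.$$
Since $t\ge t_1>a_0$ and $\tau\le b_0+o(1)$, it follows that
\begin{equation}\label{cone}
|\eta|^2\le C\,\xi\cdot\eta+o(r^2).
\end{equation}
If the $t$-axis meets $\Om^*$, then $R\cap\bar\Om^*$ is a single point. By \eqref{cone}, $T$ then maps $B_r\times[t_1,t_2]$ into a set of measure $o(r^2)$, which is impossible. Otherwise we may rotate so that $\Om^*\subset\{\eta_1>0\}$. For small $\beta>0$, the points $x$ with $|\xi_2|<-\beta\xi_1$ have mass at least $\beta r^2/C$. For these $\xi\cdot\eta\le\beta r|\eta|$, so $|\eta|\le C\beta r$ when $r$ is small. They are therefore mapped into a set of measure at most $C\beta^2r^2$, which is again impossible.
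\end{proof}

For the rest of the proof of Theorem \ref{main} we fix a ray $R_0$ meeting $\Om$. After a rigid motion and a dilation,
$$R_0=\{0\}\times[a_0,b_0],\qquad a_0<-1,\quad b_0>1,$$
and $R_0$ leaves $\Om$ at height $-1$ and enters $\Om^*$ at height $1$. Constants $C$ may depend on $R_0$ and the data.

Near the origin of $\RR^2$, the left hand side of
\begin{equation}\label{insert}
\max_{y\in\bar\Om^*}\{u(y)-|y-s|\}\le w(s)\le\min_{x\in\bar\Om}\{u(x)+|s-x|\}
\end{equation}
is semiconvex, the right hand side is semiconcave, and $u(s)$ lies between them. By Ilmanen's insertion lemma \cite{Be}, a $C^{1,1}$ function can be inserted between any two such functions. We fix a $C^{1,1}$ function $w$ satisfying \eqref{insert} in a small disc about $0$, and let $Z$ be the set of points of this disc which lie on a ray. For $z\in Z$ equality holds throughout \eqref{insert}, so $w(z)=u(z)$ and $Dw(z)$ is the horizontal part of the direction of the ray. In particular $Dw(0)=0$, and we may take $w(0)=0$.

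With $L(v)=(1+|v|^2)^{1/2}$, we define for all small $z$
$$v(z)=\frac{Dw(z)}{(1-|Dw(z)|^2)^{1/2}},\qquad G(z)=D^2L(v(z)),\qquad X(z,t)=(z+tv(z),t).$$
Then $v$ and $G$ are Lipschitz, $G(0)=I$, and $DL(v)=Dw$. The ray through $z\in Z$ is $X(z,[a(z),b(z)])$, where $b$ and $-a$ are upper semicontinuous. For a differentiable function $\varphi$ we write
$$\varphi^z(s)=\varphi(s)-\varphi(z)-D\varphi(z)\cdot(s-z).$$
If $y=X(z,t)\in\bar\Om^*$ and $\psi_y(s)=w(s)+|y-s|$, Taylor's formula gives
\begin{equation}\label{taylor}
\psi_y(s)-\psi_y(z)=w^z(s)+\frac1{2t}G(z)(s-z)\cdot(s-z)+O(|s-z|^3).
\end{equation}
By \eqref{insert}, $\psi_y$ is minimised at any point of $Z$ whose ray contains $y$. Hence, if $w$ is twice differentiable at $z\in Z$, the matrix $G(z)+tD^2w(z)$ is nonnegative for $t=b(z)$, and by duality for $t=a(z)$. It is therefore positive for $a(z)<t<b(z)$.

Next put $h_z(t)=(f-f^*)(X(z,t))$, so that $th_z(t)\le0$. A line through the interior of a convex body enters and leaves it at points depending locally Lipschitz continuously on the line. Consequently
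\begin{equation}\label{lines}
\|h_z-h_{z'}\|_{L^1(\RR)}\le C|z-z'|^\alpha.
\end{equation}
The union of the open rays through a Borel subset of $Z$ has the same mass for $f$ and for $f^*$. The Jacobian of $X$ is $J/\det G$, where $J(z,t)=\det(G(z)+tD^2w(z))$. The area formula thus yields the \emph{balance of mass}
\begin{equation}\label{balance}
\int_{a(z)}^{b(z)}h_z(t)J(z,t)\,dt=0\qquad\text{for a.e. }z\in Z.
\end{equation}
For a symmetric matrix, let $\detp$ denote the determinant if the matrix is positive, and zero otherwise. This function is nondecreasing and locally Lipschitz. At the points where \eqref{balance} holds, we obtain
\begin{equation}\label{super}
\int_{a(z)}^{b(z)}h_z(t)\detp(G(z)+tN)\,dt\ge0\qquad\text{for all }N\le D^2w(z).
\end{equation}

To use \eqref{super} we need to know that a point belongs to $Z$ and that its ray is long.

\begin{lemma}\label{touch}
There is a constant $C_0$ such that the following holds for all sufficiently small $\varrho>0$ and $z'\in Z$. Let $y\in\bar\Om^*$ have height $t<b(z')$, and let
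$$C_0|y-X(z',t)|\le\varrho\,(b(z')-t).$$
\begin{itemize}
\item[(i)] Each ray through $y$ passes through a point of $Z\cap B_{\varrho/2}(z')$.
\item[(ii)] Suppose also that $y=X(z,t)$ with $|z-z'|\le\varrho/2$, and that
$$w^z(s)\ge\tfrac12N(s-z)\cdot(s-z)\ \text{ in }B_\varrho(z),\qquad G(z)+tN\ge C_0\varrho I.$$
Then $z\in Z$ and $b(z)\ge t$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $[x',y']$ be the ray through $z'$, and let $x\in\bar\Om$ lie on a ray through $y$. Denote the directions of $y-x$ and $y'-y$ by $e(x)$ and $e'$. Then
$$\mathcal D(x):=|y-x|+|y'-y|-|y'-x|=\frac{|y-x|\,|y'-y|\,|e(x)-e'|^2}{|y-x|+|y'-y|+|y'-x|}.$$
By \eqref{mono}, $\mathcal D(x)\le\mathcal D(x')$. As the domains are a positive distance apart, this gives $|e(x)-e'|\le C|e(x')-e'|$. Both $e(x')$ and $e'$ are within $C\varrho/C_0$ of the direction of $[x',y']$. Hence so is $e(x)$, and (i) follows for large $C_0$.

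The point given by (i) minimises $\psi_y$ and lies in $B_\varrho(z)$. By \eqref{taylor}, the only minimiser of $\psi_y$ in this disc is $z$, which proves (ii).
\end{proof}

When $y=X(z,t)$, the two conditions on the position of $y$ and $z$ in Lemma \ref{touch} hold as soon as $\varrho\ge C|z-z'|/(b(z')-t)$.

\section{Blow-up limits}\label{blow}

The functions $r^{-2}w(r\,\cdot)$ have uniformly bounded second derivatives. A \emph{blow-up} is a limit of these functions in $C^1_{\rm loc}(\RR^2)$ along a sequence $r_j\to0$. The set of blow-ups is closed, and it is invariant under the rescalings $W\mapsto R^{-2}W(R\,\cdot)$.

For $W\in C^{1,1}(\RR^2)$, we measure global support from below and from above by
$$\nu_\pm(\xi)=\sup\Big\{c\ \Big|\ \pm W^\xi+\tfrac{1-c}2|\cdot-\xi|^2\ge0\ \text{ in }\RR^2\Big\}.$$
The parameter $c$ corresponds to the height $t=\pm1/(1-c)$. We set $k_\pm(c)=t^4|h_0(t)|$ when $0<c<1$ and this height lies in $(a_0,b_0)$, and $k_\pm(c)=0$ for the remaining $c>0$. Thus $k_\pm$ extends to a positive continuous function on an interval $[0,\ell_\pm]$, $\ell_\pm>0$, and vanishes beyond it. Under this change of variable, the two parts of the integral in \eqref{balance} take the form
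$$\mathcal M_\pm(\nu,M)=\int_0^\nu k_\pm(c)\detp\big((1-c)I\pm M\big)\,dc.$$

We shall use Jensen's lemma \cite[Lemma A.3]{CIL} in the following form. If a continuous semiconvex function on a closed ball attains its maximum only in the interior, then the maximum points of its perturbations by linear functions of slope less than $\delta$ form a set of positive measure, for every $\delta>0$. Such points can therefore be chosen outside any given null set.

\begin{theorem}\label{limit}
Every blow-up $W$ satisfies $\nu_\pm(0)>0$, $-I\le D^2W\le I$, and
\begin{equation}\label{model}
\mathcal M_+(\nu_+,D^2W)=\mathcal M_-(\nu_-,D^2W)\qquad\text{a.e. in }\RR^2.
\end{equation}
\end{theorem}

\begin{proof}
Suppose that $z_j\in Z$, $z_j/r_j\to\xi$, $a(z_j)\to a$ and $b(z_j)\to b$. Then $a_0\le a\le-1$ and $1\le b\le b_0$. Passing to the limit in \eqref{taylor} and its dual, we get
\begin{equation}\label{usc}
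\nu_+(\xi)\ge1-1/b,\qquad\nu_-(\xi)\ge1-1/|a|.
\end{equation}
The choice $z_j=0$ shows that $\nu_\pm(0)>0$.

(i) \emph{The Hessian bound.} Let $\Sigma$ be the closed set where both $\nu_\pm\ge0$. For $\eta\in\RR^2$ and $1<t<b_0$, apply Lemma \ref{touch}(i) to $y=(r_j\eta,t)$ and $z'=0$. By \eqref{usc} we find $\xi\in\Sigma$ with $\eta=\xi+tDW(\xi)$ and $|\xi|\le C|\eta|/(b_0-t)$. Letting $t\to1$ and using duality, we see that both mappings $\xi\mapsto\xi\pm DW(\xi)$ send $\Sigma$ onto $\RR^2$. Now define
$$U_\pm(\eta)=\tfrac12|\eta|^2-\inf_\xi\{\pm2W(\xi)+|\xi-\eta|^2\}.$$
Testing with $\xi=(\eta_++\eta_-)/2$ gives $U_+(\eta_+)+U_-(\eta_-)\ge\eta_+\cdot\eta_-$. Equality holds precisely when $\xi\in\Sigma$ and $\eta_\pm=\xi\pm DW(\xi)$. By the surjectivity just proved, $U_+$ and $U_-$ are finite and are Legendre transforms of each other. Given any $\xi$, let $\eta_+$ minimise $U_++\frac12|\cdot-2\xi|^2$. Then $\eta_-=2\xi-\eta_+$ is a subgradient of $U_+$ at $\eta_+$, so equality holds and $\xi\in\Sigma$. Thus $\Sigma=\RR^2$, which is the required bound.

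(ii) \emph{The equation.} Let $W$ be twice differentiable at $\xi$, with Hessian $M$. By duality it suffices to prove $\mathcal M_+\le\mathcal M_-$ at $\xi$, and for this we may assume $\nu_+(\xi)>0$. Fix $0<c<\min\{\nu_+(\xi),\ell_+\}$ and put $t=1/(1-c)\in(1,b_0)$. Then $I+tM>0$, and we choose $N<M$ with $I+tN>0$.

The function $W^\xi-\frac12N(\cdot-\xi)\cdot(\cdot-\xi)$ has a strict minimum at $\xi$ over some disc $\bar B_\delta(\xi)$. By Jensen's lemma there are points $z_j$ of twice differentiability of $w$, outside the null subset of $Z$ where \eqref{balance} fails, such that $z_j/r_j\to\xi$ and
\begin{equation}\label{loc}
w^{z_j}(s)\ge\tfrac12N(s-z_j)\cdot(s-z_j)\qquad\text{for }s/r_j\in B_\delta(\xi).
\end{equation}
The points $y_j=X(z_j,t)$ lie in $\Om^*$ for large $j$. By Lemma \ref{touch}(i), a ray through $y_j$ passes through a point $s_j\in Z$ with $s_j=O(r_j)$, and $s_j$ minimises $\psi_{y_j}$. After rescaling, the functions in \eqref{taylor} converge locally uniformly to $W^\xi+|\cdot-\xi|^2/2t$. Since $c<\nu_+(\xi)$, the only minimiser of this limit is $\xi$. Hence $s_j/r_j\to\xi$, and then \eqref{taylor} and \eqref{loc} force $s_j=z_j$ for large $j$.

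Thus $z_j\in Z$, $b(z_j)\ge t$ and $D^2w(z_j)\ge N$. By \eqref{super},
$$\int_0^t|h_{z_j}(\tau)|\detp(G(z_j)+\tau N)\,d\tau\le\int_{a(z_j)}^0h_{z_j}(\tau)\detp(G(z_j)+\tau N)\,d\tau.$$
Using \eqref{lines} and \eqref{usc}, we obtain $\mathcal M_+(c,N)\le\mathcal M_-(\nu_-(\xi),N)$. We conclude by letting $N\to M$ and then $c\to\min\{\nu_+(\xi),\ell_+\}$.
\end{proof}

\section{Global convexity}\label{global}

In this section a \emph{solution} is a function $W\in C^{1,1}(\RR^2)$ with $W(0)=0$, $DW(0)=0$ and $-I\le D^2W\le I$ which satisfies \eqref{model}. Rescalings of solutions are solutions. A point is \emph{good} if $DW$ is differentiable there and \eqref{model} holds there.

We begin with the quadratic solutions. If the eigenvalues of the Hessian are $c_+-1\le1-c_-$, equation \eqref{model} reads
\begin{equation}\label{curve}
\int_0^{c_+}k_+(x)(c_+-x)(2-c_--x)\,dx=\int_0^{c_-}k_-(x)(c_--x)(2-c_+-x)\,dx.
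\end{equation}
The left side minus the right side is a $C^{1,1}$ function on the triangle $c_\pm\ge0$, $c_++c_-\le2$. Away from the origin, its derivative in $c_+$ is positive and its derivative in $c_-$ is negative. Hence \eqref{curve} defines an increasing function $c_-=\gamma(c_+)$ on an interval $[0,\bar c]$, with $\gamma(0)=0$ and $\bar c+\gamma(\bar c)=2$. In $(0,\bar c)$ it is locally $C^{1,1}$, with $\gamma'>0$. Near the origin the same difference is $C^2$, with quadratic part $k_+(0)c_+^2-k_-(0)c_-^2$. Implicit differentiation therefore gives
\begin{equation}\label{gamma}
\gamma'(c)\to\big(k_+(0)/k_-(0)\big)^{1/2},\qquad c\,\gamma''(c)\to0\qquad\text{as }c\to0.
\end{equation}

To each \emph{level} $c\in[0,\bar c]$ we associate $c_+=c$, $c_-=\gamma(c)$ and
$$\Lambda=2-c_+-c_-,\qquad W_\pm=\pm W+\tfrac12(1-c_\pm)|z|^2,\qquad A_\pm=D^2W_\pm.$$
Then $A_++A_-=\Lambda I$, and $\nu_\pm(z)\ge c_\pm$ means that $W_\pm$ lies above its tangent plane at $z$. We say that $W$ is \emph{convex at level $c$} if both $W_+$ and $W_-$ are convex. Every solution is convex at level $0$, and our aim is to raise the level.

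The next lemma contains all that we use of the equation. It depends on there being only two eigenvalues.

\begin{lemma}\label{gain}
For each $c_0\in[0,\bar c)$ there is $\kappa\in(0,\frac12)$ with the following property. Let $c\in[c_0,c_0+\kappa]$ be a positive level, let $0<\lambda\le\kappa$, and set
$$\omega(\lambda)=\kappa\min\{\lambda,\sqrt{c\lambda}\}.$$
At any good point where $\nu_+\ge c_+$, and for any orthonormal basis $e,e^\perp$,
$$A_+e\cdot e\ge\lambda\quad\Longrightarrow\quad A_+e^\perp\cdot e^\perp\le\Lambda-\omega(\lambda).$$
The same holds with $+$ replaced by $-$.
\end{lemma}

\begin{proof}
For small $\kappa$, the quantities $\Lambda$, $\gamma'$ and $c_-/c_+$ are bounded above and below by positive constants independent of $\kappa$. So it suffices to treat one sign. Let $p\ge0$ and $q$ be the least eigenvalues of $A_+$ and $A_-$. Since $\nu_+\ge c_+$ and $\nu_-\le c_-+q$, equation \eqref{model} gives
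\begin{multline}\label{pq}
\int_0^{c_+}k_+(x)(c_++p-x)(2-c_--q-x)\,dx\\
\le\int_0^{c_-+q}k_-(x)(c_-+q-x)(2-c_+-p-x)\,dx.
\end{multline}
The left side increases with $p$ and decreases with $q$, and the right side does the opposite. By \eqref{curve} they agree when $p=q=0$. Hence $q\ge0$.

Write $\omega=\omega(\lambda)$, and suppose first that $p\ge\lambda/2$. If $q\le\omega$, then \eqref{pq} remains true with $(p,q)$ replaced by $(\lambda/2,\omega)$. Subtracting \eqref{curve}, we get
$$c\lambda\le C(c\,\omega+\omega^2)\le 2C\kappa\,c\lambda,$$
which is false for small $\kappa$. So $q>\omega$, and $A_+\le(\Lambda-\omega)I$. If instead $p<\lambda/2$, then
$$A_+e^\perp\cdot e^\perp=\tr A_+-A_+e\cdot e\le p+\Lambda-q-\lambda\le\Lambda-\lambda/2.\qedhere$$
\end{proof}

Lemma \ref{gain} applies only where $W_+$ has a global support. We therefore transfer it to convex envelopes. Consider an open interval of levels in $(c_0,c_0+\kappa)$ for which both $W_\pm$ grow superlinearly. Let $d_\pm(z,c_\pm)\ge0$ be the difference between $W_\pm$ and its convex envelope at $z$. Explicitly,
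$$d_\pm(z,c_\pm)=\sup\sum_i\theta_i\Big\{\pm W(z)\mp W(z+\zeta_i)+\tfrac12(c_\pm-1)|\zeta_i|^2\Big\},$$
the supremum being over all finite convex combinations with $\sum\theta_i\zeta_i=0$. Thus $d_\pm+|z|^2$ is convex in $(z,c_\pm)$, and $d_\pm$ is nondecreasing in $c_\pm$. By Aleksandrov's theorem, $d_\pm$ has a second order expansion almost everywhere. We use primes for its derivatives with respect to $c_\pm$, and write
$$H_\pm=A_\pm-D_z^2d_\pm\ge0$$
for the Hessian of the envelope.

\begin{lemma}\label{env}
Let $z$ be a good point, let $d_+$ have a second order expansion at $(z,c_+)$, and let $0<\lambda\le\kappa$. Then at this point:
\begin{itemize}
\item[(i)] if $H_+\ge\lambda I$, then $d_+'=0$ and $H_+\le(\Lambda-\omega(\lambda))I$;
\item[(ii)] if $d_+'>0$ and $2\lambda d_+''\le d_+'$, then $H_+\le(\Lambda-\omega(\lambda))I$.
\end{itemize}
The same holds with $+$ replaced by $-$.
\end{lemma}

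\begin{proof}
If $d_+>0$, then $z$ lies in the relative interior of a segment or a nondegenerate triangle on which the envelope is affine, and at whose vertices it agrees with $W_+$. In particular $H_+$ is singular.

In case (i) we thus have $d_+=0$, which is the minimum value of $d_+$. Hence $d_+'=0$, $A_+\ge H_+\ge\lambda I$ and $\nu_+(z)\ge c_+$. Lemma \ref{gain}, applied for every $e$, gives the assertion.

In case (ii) we have $d_+>0$. For a triangle, $H_+=0$ and there is nothing to prove, as $\omega(\lambda)\le\Lambda$. So let
$$z=\theta_0z_0+\theta_1z_1,\qquad z_1-z_0=\ell e,\qquad |e|=1,$$
where $\theta_0,\theta_1,\ell>0$ and $\theta_0+\theta_1=1$. Then $H_+e=0$. After subtracting an affine function we may assume that $W_+\ge0$ and $W_+(z_0)=W_+(z_1)=0$.

Keeping the function $W_+$ fixed, let $\Pi(\zeta,\mu)$ be the second order Taylor polynomial of $W_+(\zeta)-d_+(\zeta,c_++\mu)$ at $(z,0)$. Its Hessian in $\zeta$ is $H_+$, and $\Pi(z,\mu)=-d_+'\mu-\frac12d_+''\mu^2$. Consider the locally $C^{1,1}$ function
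\begin{multline*}
\Phi(\zeta_0,\zeta_1,\theta,\mu)=(1-\theta)W_+(\zeta_0)+\theta W_+(\zeta_1)\\
-\tfrac12\mu\,\theta(1-\theta)|\zeta_1-\zeta_0|^2-\Pi\big((1-\theta)\zeta_0+\theta\zeta_1,\mu\big).
\end{multline*}
It vanishes at $Y_0=(z_0,z_1,\theta_1,0)$, and the definition of $d_+$ gives $\Phi(Y)\ge-o(|Y-Y_0|^2)$. So $D\Phi(Y_0)=0$, and $\Phi+\eta|Y-Y_0|^2$ has a strict local minimum at $Y_0$ for each $\eta>0$. By Jensen's lemma there are points $Y\to Y_0$, with $\zeta_0$ and $\zeta_1$ good, each of which minimises a linear perturbation of this function over a fixed ball.

We claim that $\nu_+(\zeta_i)\ge c_+-C\eta$ when such a point $Y$ is close to $Y_0$. Vary $\zeta_i$ alone. Since $H_+\ge0$ and $\mu\to0$, we see that $W_++C\eta|\cdot|^2$ lies above its tangent plane at $\zeta_i$ in a fixed neighbourhood of $z_i$. It does so outside this neighbourhood as well, because it exceeds its tangent plane at $z_i$ by at least $C\eta|\cdot-z_i|^2$, and $\zeta_i\to z_i$. This proves the claim.

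Now let $Y\to Y_0$ and then $\eta\to0$. Along a subsequence, $D^2W_+(\zeta_i)$ converges to a matrix $A_i$. By the claim and continuity in the level, the implication in Lemma \ref{gain} holds for $A_0$ and $A_1$. Moreover the Hessian of $\Phi$ at $Y_0$, computed with $A_i$ in place of $D^2W_+(z_i)$, is nonnegative. We test this in two ways. Translating $\zeta_0$ and $\zeta_1$ together gives
\begin{equation}\label{avg}
H_+\le\theta_0A_0+\theta_1A_1.
\end{equation}
Next take $\zeta_0=z_0-xe$ and $\zeta_1=z_1$, and adjust $\theta$ so that the mean stays at $z$. Then $\theta(1-\theta)|\zeta_1-\zeta_0|^2=(\theta_1\ell+x)\theta_0\ell$. The terms of first and second order in $(x,\mu)$ give
$$d_+'=\tfrac12\theta_0\theta_1\ell^2,\qquad\theta_0(A_0e\cdot e)x^2-\theta_0\ell\,x\mu+d_+''\mu^2\ge0.$$
By the hypothesis of (ii), it follows that
$$\theta_0^2\ell^2\le4\theta_0(A_0e\cdot e)\,d_+''\le\theta_0^2\theta_1\ell^2(A_0e\cdot e)/\lambda.$$
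Thus $A_0e\cdot e\ge\lambda$, and in the same way $A_1e\cdot e\ge\lambda$. Lemma \ref{gain} and \eqref{avg} now give $H_+e^\perp\cdot e^\perp\le\Lambda-\omega(\lambda)$. As $H_+e=0$, this proves (ii).
\end{proof}

We can now prove the central result.

\begin{theorem}\label{raise}
Let $W$ be a solution which is convex at a level $c_0<\bar c$. Suppose that at this level
\begin{equation}\label{growth}
\liminf_{|z|\to\infty}W_+(z)/|z|^2>0\quad\text{and}\quad\liminf_{|z|\to\infty}W_-(z)/|z|^2>0.
\end{equation}
Then $W$ is convex at some level $c>c_0$.
\end{theorem}

\begin{proof}
Choose $\tau_0\in(0,\kappa)$ so that \eqref{growth} still holds at level $c_0+\tau_0$. We replace $W$ by $R^{-2}W(R\,\cdot)$, with $R$ so large that $W_\pm\ge-1$ at this level. None of the constants below depends on $R$. For $0\le\tau\le\tau_0$ put
$$d(z,\tau)=d_+(z,c_0+\tau)+d_-\big(z,\gamma(c_0+\tau)\big).$$
Both terms vanish at $\tau=0$, and they are at most $2$ on $\bar B_1$ at $\tau=\tau_0$. By convexity in $c_\pm$, there is a constant $K$ with
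\begin{equation}\label{lin}
0\le d(z,\tau)\le K\tau\qquad\text{on }\bar B_1\times[0,\tau_0].
\end{equation}

(i) \emph{A barrier.} Let $\eps\in(0,1)$ be a small constant, to be fixed. Choose $0<\tau_1\le\eps\tau_0$ so that $\tau|\gamma''(c_0+\tau)|\le\eps$ for almost every $\tau\le\tau_1$. When $c_0=0$ this is possible by \eqref{gamma}. Define $\tau_2$ by $\eps\log(1+\tau_1/\tau_2)=1$, and set
$$\chi=|z|^2-\tfrac12+\eps\log(1+\tau/\tau_2),\qquad\Theta=8K\tau\max\{\chi,0\}^3$$
on the cylinder $\bar B_1\times[0,\tau_1]$. There $\chi\le3/2$, $0<\tau\chi_\tau\le\eps$ and $\chi_{\tau\tau}\le0$. Where $\chi>0$ we compute
$$\Theta_\tau=8K\chi^2(\chi+3\tau\chi_\tau),\qquad\Theta_{\tau\tau}\le48K\chi\chi_\tau(\chi+\tau\chi_\tau),$$
so that
\begin{equation}\label{bar}
\Theta_{\tau\tau}\le\frac{6\eps}{\tau\chi}\,\Theta_\tau,\qquad D_z^2\Theta\le C\tau\chi I.
\end{equation}
Here and below $C$ is independent of $\eps$. If $|z|=1$ or $\tau=\tau_1$, then $\chi\ge1/2$. By \eqref{lin}, therefore, $d\le\Theta$ on the boundary of the cylinder.

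(ii) \emph{The maximum principle.} Suppose that $d-\Theta$ has a positive maximum. It is attained at an interior point, near which $d$ is semiconvex. By Jensen's lemma there is a sequence of points $(z,\tau)$ converging to this point such that $z$ is good, $d_\pm$ and $\gamma$ have second order expansions, and
$$D(d-\Theta)\to0,\qquad D^2(d-\Theta)\le o(1).$$
At these points convexity in $c_\pm$ gives $d_\tau\ge d/(C\tau)$. Hence $\Theta_\tau>0$, and so $\chi>0$, at the maximum point. We fix a point far along the sequence. There, by \eqref{bar},
\begin{equation}\label{atmax}
d_\tau>0,\qquad d_{\tau\tau}\le\frac{7\eps}{\tau\chi}\,d_\tau,\qquad H_++H_-=\Lambda I-D_z^2d\ge(\Lambda-C\tau\chi)I.
\end{equation}
We have $d_\tau=d_+'+\gamma'd_-'$ and $d_{\tau\tau}=d_+''+(\gamma')^2d_-''+\gamma''d_-'$, with $d_\pm',d_\pm''\ge0$. By the choice of $\tau_1$,
$$d_+''+d_-''\le\frac{C\eps}{\tau\chi}\max\{d_+',d_-'\}.$$
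Assume that $d_+'\ge d_-'$, the other case being symmetric. Then $d_+'>0$, and Lemma \ref{env}(ii) applies with $\lambda=\tau\chi/(C\eps)\le\kappa$.

Since $c\ge\tau$ and $\chi\le3/2$, we have $\omega(\beta\tau\chi)\ge\frac12\kappa\sqrt\beta\,\tau\chi$ for $\beta\ge1$. Thus
$$H_+\le(\Lambda-C^{-1}\eps^{-1/2}\tau\chi)I.$$
For small $\eps$, \eqref{atmax} then gives $H_-\ge C^{-1}\eps^{-1/2}\tau\chi I$, with a larger constant $C$. Lemma \ref{env}(i) yields
$$H_-\le(\Lambda-C^{-1}\eps^{-1/4}\tau\chi)I.$$
Using \eqref{atmax} once more, we find $H_+>0$ if $\eps$ is small enough. By Lemma \ref{env}(i) this implies $d_+'=0$, a contradiction.

Consequently $d\le\Theta$. Define $\tau_3>0$ by $\eps\log(1+\tau_3/\tau_2)=1/4$. Then $d(\cdot,\tau_3)=0$ in $B_{1/2}$. For the original function $W$ this says that, at level $c_0+\tau_3$, both $W_\pm$ agree with their convex envelopes in $B_{R/2}$. Since $\tau_3$ is independent of $R$, the theorem follows.
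\end{proof}

\begin{corollary}\label{quad}
Some blow-up of $w$ is a quadratic polynomial.
\end{corollary}

\begin{proof}
Take any blow-up $W$, and let $c_0$ be the largest level at which it is convex. All quantities below refer to this level. If $c_0=\bar c$, then $A_++A_-=0$, so $A_\pm=0$ and $W$ is quadratic. Otherwise \eqref{growth} fails, by Theorem \ref{raise}. By duality we may assume that $W_+(z_j)/|z_j|^2\to0$ for a sequence $|z_j|\to\infty$. Since $\nu_+(0)>0$, this forces $c_0>0$.

Rescaling by $R=|z_j|$ and passing to a limit, we obtain a new blow-up, again called $W$. It is convex at level $c_0$, and $W_+$ vanishes at a unit vector, say $e_1$. The nonnegative convex function $W_+$ then vanishes on $[0,e_1]$, together with its gradient. So does
$$V=W+\tfrac12(1-c_+)z_1^2-\tfrac12(1-c_-)z_2^2.$$
The functions $V_{11}=A_+e_1\cdot e_1$ and $-V_{22}=A_-e_2\cdot e_2$ are nonnegative and bounded. We have $\nu_\pm\ge c_\pm$ everywhere and $c_0>0$, so Lemma \ref{gain} shows that each of them is at least a fixed positive multiple of the other, almost everywhere. Thus $V_{11}+\beta V_{22}=0$, with a measurable coefficient $\beta$ lying between two positive constants.

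In the strip $0<z_1<1$ we have $V\le0$, by concavity in $z_2$. The strong maximum principle \cite[Theorem 9.6]{GT} gives $V=0$ in the strip. Then $V\ge0$ in $\RR^2$, by convexity in $z_1$, and the same principle gives $V\equiv0$.
\end{proof}

The idea of passing an elliptic inequality to the convex envelope, as in \eqref{avg}, is due to Alvarez, Lasry and Lions \cite{ALL}. In the proof above the envelopes of $W$ and of its dual $-W$ are coupled along the curve \eqref{curve}, and the level is used as an additional independent variable. Theorem \ref{raise} plays the part of Pogorelov's interior estimate when $c_0=0$, and that of a Harnack inequality for second derivatives when $c_0>0$.

\section{Local regularity}\label{local}

We now pass from a quadratic blow-up to regularity. The scheme is that of Caffarelli \cite{Ca} and of Savin's small perturbation theorem \cite{Sv}. Those results cannot be quoted directly, since \eqref{balance} holds only on $Z$ and involves the unknown functions $a$ and $b$.

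\begin{theorem}\label{eps}
The set $Z$ contains a neighbourhood of $0$, in which $w$ is of class $C^{2,\alpha}$.
\end{theorem}

\begin{proof}
Let $P_0$ be a quadratic blow-up, with Hessian $M_0$. By \eqref{usc}, $I+tM_0>0$ for $a_0<t<b_0$. We shall choose, in this order, a small $\vartheta$, a large $K$, a small $\eps_0$ and a small $\rho$. Constants $C$ are independent of these choices, while constants $C'$ may depend on $\vartheta$ and $K$. Put
$$\eps(r)=\eps_0(r/\rho)^\alpha,\qquad r_0=\eps_0^{2/(1-\alpha)}\rho,\qquad r_j=\vartheta^jr_0.$$
As $P_0$ is a blow-up, we can take $\rho^\alpha\le\eps_0^2$ such that $|w-P_0|\le\eps(r_0)r_0^2$ in $B_{2\rho}$. Note that
\begin{equation}\label{scales}
r^\alpha\le\eps_0\,\eps(r)\ \text{ for all }r,\qquad r/\rho\le\eps_0\,\eps(r)\ \text{ for }r\le r_0.
\end{equation}
Fix $z_0\in B_{r_0}$. We construct quadratic polynomials $P_j$ such that
\begin{equation}\label{ind}
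|w-P_j|\le\eps(r_j)r_j^2\qquad\text{in }B_{r_j}(z_0).
\end{equation}
Suppose that $P_0,\dots,P_j$ have been found, and write $r=r_j$, $\eps=\eps(r)$ and $M=D^2P_j$. Summing the differences of successive polynomials, we have
\begin{equation}\label{tail}
|M-M_0|\le C'\eps_0,\qquad|w-P_j|\le C'\eps(\varrho)\varrho^2\ \text{ in }B_\varrho(z_0),\quad r\le\varrho\le\tfrac32\rho.
\end{equation}
Let $\tilde w=(\eps r^2)^{-1}(w-P_j)(z_0+r\,\cdot)$, so that $|\tilde w|\le1$ in $B_1$, and define the contact sets
$$\Gamma_\pm=\{\xi\in B_{3/4}\mid\pm\tilde w^\xi\ge-K|\cdot-\xi|^2\text{ in }B_1\}.$$
They have positive measure already for $K=16$. Indeed, for each $\zeta\in B_{1/4}$, a minimiser $\xi$ of $\pm\tilde w+16|\cdot-\zeta|^2$ over $\bar B_1$ belongs to $\Gamma_\pm$, and $\zeta$ is a Lipschitz function of $\xi$.

(i) \emph{Rays through contact points.} Let $z=z_0+r\xi$ with $\xi\in\Gamma_+$. Then $|D\tilde w(\xi)|\le CK$, and \eqref{tail} gives
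\begin{equation}\label{below}
w^z(s)\ge\tfrac12\big(M-C'\eps(\varrho)I\big)(s-z)\cdot(s-z)\quad\text{in }B_\varrho(z),\quad r\le\varrho\le\rho.
\end{equation}
Apply Lemma \ref{touch}(ii) with $z'=0$, $\varrho=\rho$ and $t=(1+b_0)/2$. We obtain $z\in Z$ and $b(z)\ge(1+b_0)/2$. The dual statement holds for $\Gamma_-$.

Let $a_*=\inf a$ and $b_*=\sup b$, taken over $Z\cap B_r(z_0)$. We claim that, if $|N-M|\le C'\eps$,
\begin{equation}\label{end}
\int_{b(z)}^{b_*}|h_z(t)|\detp(G(z)+tN)\,dt\le C'\big(\eps^{(3-\alpha)/2}+r/\rho\big).
\end{equation}
Let $b(z)<t<b_*$ and $h_z(t)\ne0$, and put $\delta=b_*-t$. The range $\delta\le Cr/\rho$ contributes at most $Cr/\rho$. Otherwise choose $z'\in Z\cap B_r(z_0)$ with $b(z')-t\ge\delta/2$, and take $\varrho=Cr/\delta\in[r,\rho]$. The conclusion of Lemma \ref{touch}(ii) is false for this $t$. In view of \eqref{below} and \eqref{scales}, the least eigenvalue therefore satisfies
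\begin{equation}\label{focal}
\lambda_{\min}(G(z)+tN)\le C'\eps(\varrho)\le C'\eps\,\delta^{-\alpha}.
\end{equation}
Hence the range $\delta\le\sqrt\eps$ contributes at most $C'\eps^{(3-\alpha)/2}$. For $\delta\ge\sqrt\eps$, the integrand is at most $C'\eps^{1-\alpha/2}$, and it vanishes unless $0<\lambda_{\min}\le C'\eps^{1-\alpha/2}$. This confines $t$ to an interval of length $C'\eps^{1-\alpha/2}$, because the least eigenvalue of $G(z)+tN$ relative to $G(z)$ is an affine function of $t\ge0$ with value $1$ at $t=0$. Since $2-\alpha\ge(3-\alpha)/2$, we obtain \eqref{end}.

(ii) \emph{Linearisation.} Define
$$F(N)=-\int_{a_*}^{b_*}h_{z_0}(t)\detp(G(z_0)+tN)\,dt.$$
Then $F(M+E)=F(M)+\tr(AE)+O(|E|^2)$, where
$$A=\int|t\,h_{z_0}(t)|\operatorname{cof}(G(z_0)+tM)\,dt,$$
the integral being over those $t\in(a_*,b_*)$ for which $G(z_0)+tM>0$. To see this, note that the heights at which only one of the two matrices is positive form a set of measure $O(|E|)$, on which the error is $O(|E|)$. As $b_*\ge(1+b_0)/2$, we have $C^{-1}I\le A\le CI$. Put
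$$\mathcal L=\tr(AD^2),\qquad m=-F(M)/\eps,\qquad\delta_0=C'\eps_0^{(1-\alpha)/2}.$$

In \eqref{super} we may lower $a(z)$ to $a_*$, since $h_z\ge0$ at negative heights. We raise $b(z)$ to $b_*$ by \eqref{end}, and replace $h_z,G(z)$ by $h_{z_0},G(z_0)$ using \eqref{lines}. Together with \eqref{scales}, this shows that for almost every $\xi\in\Gamma_+$,
$$\tr(AE)\le m+\delta_0\qquad\text{whenever }E\le D^2\tilde w(\xi),\ |E|\le K^2.$$
The dual inequality holds on $\Gamma_-$. Taking $E=\mp32I$ at the contact points found above for $K=16$, we get $|m|\le C$. Moreover
\begin{equation}\label{linear}
\pm(\mathcal L\tilde w-m)\le\delta_0\qquad\text{a.e. on }\Gamma_\pm.
\end{equation}
For if $\mathcal L\tilde w(\xi)>m+\delta_0$, the segment from $-2KI$ to $D^2\tilde w(\xi)$ contains a matrix $E$ with $m+\delta_0<\tr(AE)\le m+1$. This matrix satisfies $|E|\le CK\le K^2$, a contradiction.

(iii) \emph{Harmonic approximation.} Let $Q(\xi)=\frac12A^{-1}\xi\cdot\xi$, let $k$ be large, and take $K=Ck^2$. For $\zeta\in\bar B_{1/2}$ set
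$$\tilde w_k(\zeta)=\min_{\xi\in\bar B_1}\{\tilde w(\xi)+kQ(\xi-\zeta)\}.$$
A minimiser $\xi$ lies in $\Gamma_+$, within $Ck^{-1/2}$ of $\zeta$, and $\zeta=\xi+k^{-1}AD\tilde w(\xi)$. On the set $S$ of all minimisers, the differential of this Lipschitz mapping has nonnegative eigenvalues. By \eqref{linear} and the arithmetic-geometric mean inequality, its Jacobian is at most $1+C/k$ almost everywhere on $S$. Hence $|B_{1/2}\setminus S|\le Ck^{-1/2}$.

Now let $\underline w=\tilde w_{k^2}\le\tilde w$. At a point $\xi\in S\cap B_{1/2}$ we have $|D\tilde w(\xi)|\le C\sqrt k$ and $\tilde w^\xi\ge-kQ(\cdot-\xi)$, so $\tilde w(\xi)-\underline w(\xi)\le C/k$. Consequently
$$\int_{B_{1/2}}(\tilde w-\underline w)\le Ck^{-1/2}.$$
Lipschitz mappings preserve null sets. So for almost every $\zeta$, \eqref{linear} holds at a minimiser $\xi$ defining $\underline w(\zeta)$, and translating $\xi$ and $\zeta$ together gives $D^2\underline w(\zeta)\le D^2\tilde w(\xi)$. As $\underline w$ is semiconcave, $\mathcal L\underline w\le m+\delta_0$ in the sense of distributions. By duality there is also $\overline w\ge\tilde w$, with the same integral bound, such that $\mathcal L\overline w\ge m-\delta_0$.

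The mean value inequality now gives $\overline w-\underline w\le C(k^{-1/2}+\delta_0)$ in $\bar B_{1/4}$. Let $\varphi$ solve $\mathcal L\varphi=m$ in $B_{1/4}$, with $\varphi=\tilde w$ on the boundary. Comparison with $\underline w$ and $\overline w$ yields $|\tilde w-\varphi|\le C(k^{-1/2}+\delta_0)$. If $\tilde P$ is the second order Taylor polynomial of $\varphi$ at $0$, then
$$|\tilde w-\tilde P|\le C(\vartheta^3+k^{-1/2}+\delta_0)\qquad\text{in }B_\vartheta.$$
We choose $\vartheta$, then $k$, then $\eps_0$, so that the right side is at most $\vartheta^{2+\alpha}$. This proves \eqref{ind} for $j+1$.

Since \eqref{ind} holds for all $j$ and all $z_0\in B_{r_0}$, the function $w$ is $C^{2,\alpha}$ near $0$. By step (i), each such $z_0$ is a limit of points of $Z$, and hence belongs to $Z$.
\end{proof}

The estimate \eqref{focal} says that a ray can stop well short of a neighbouring ray only near a focal point, where little mass is at stake. It replaces the Lipschitz continuity of the distance to the cut locus \cite{IT,LN}, which needs more smoothness than is available here.

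\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal T$ be the union of the relative interiors of the rays which meet $\Om$. By Lemma \ref{inner}, $\mathcal T\cap\Om=\Om\setminus\mathcal E$ and $\mathcal T\cap\Om^*=\Om^*\setminus\mathcal E$. We work near one such ray $R_0$.

(i) For $1<t<b_0$ we have $I+tD^2w(0)>0$. Theorem \ref{eps} and Lemma \ref{touch}(ii), with $z'=0$, show that $b(z)\ge t$ for all small $z$. With the dual statement, it follows that $X$ is a $C^{1,\alpha}$ diffeomorphism of a neighbourhood of $\{0\}\times(a_0,b_0)$ onto an open subset of $\mathcal T$. There $Du\circ X=(v,1)/L(v)$ is $C^{1,\alpha}$. Thus $\mathcal T$ is open and $u$ is locally $C^{2,\alpha}$ in it.

(ii) Let $\mu_z(t)=h_z(t)J(z,t)$ for $a(z)<t<b(z)$, and $\mu_z(t)=0$ otherwise. We claim that for small $z,z'$,
\begin{equation}\label{L1}
\|\mu_z-\mu_{z'}\|_{L^1(\RR)}\le C|z-z'|^\alpha.
\end{equation}
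By \eqref{lines} and Theorem \ref{eps}, the functions $h_z(t)\detp(G(z)+tD^2w(z))$ satisfy such an estimate. It remains to consider heights between the ends of the two rays, say $b(z)<t<b(z')$. Put $\varrho=C|z-z'|/(b(z')-t)$. As in \eqref{focal}, Lemma \ref{touch}(ii) gives
$$|h_z(t)|\detp(G(z)+tD^2w(z))\le C\varrho^\alpha$$
when $\varrho$ is small, and this bound is trivial otherwise. Since $\alpha<1$, integration in $t$ proves \eqref{L1}.

Hence the flux $m(z,t)=\int_{-\infty}^t\mu_z$ is $C^\alpha$. By \eqref{balance} and continuity, it vanishes at $t=b(z)$ for every small $z$. The conditional measures of $f$ and $f^*$ on a ray are proportional to the positive and negative parts of $\mu_z$. The monotone mapping and the transport density are therefore given by
\begin{equation}\label{formula}
TX(z,t)=X(z,\tau),\quad m(z,t)+m(z,\tau)=m(z,0),\qquad\sigma\circ X=\frac{L(v)\,m}{J},
\end{equation}
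where $t<0<\tau$. At the points corresponding to $\mathcal T\cap\Om$ and $\mathcal T\cap\Om^*$, the derivative of $m$ with respect to height is continuous, and it is positive and negative respectively. So \eqref{formula} defines an increasing bijection between the parts of each open ray in $\Om$ and in $\Om^*$. Moreover $\tau$ is locally a $C^\alpha$ function of $(z,t)$, and $t$ is locally a $C^\alpha$ function of $(z,\tau)$. The continuous representatives obtained from different rays $R_0$ agree where they overlap, and (ii) follows.

(iii) By \eqref{formula}, $\sigma$ is locally $C^\alpha$ in $\mathcal T$, and we may take $\sigma=0$ elsewhere. The function $J(0,\cdot)$ is a product of two affine functions which are positive on $(a_0,b_0)$. Hence
$$\frac{J(0,\tau)}{J(0,t)}\le\Big(\frac{b_0-\tau}{b_0-t}\Big)^2\qquad\text{for }a_0<\tau\le t\le0.$$
It follows that at a point $x$ lying before the midpoint of the gap between the two bodies, $\sigma(x)$ is at most $C$ times the length of the part of its ray which lies in $\Om$ and precedes $x$. Here $C$ is independent of the ray. The dual bound holds beyond the midpoint.

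Let $x_j\in\mathcal T$ converge to $x\notin\mathcal T$. Along a subsequence their rays converge to part of a ray $R$ through $x$. If $x$ is an end point of $R$, the bounds above give $\sigma(x_j)\to0$. Otherwise $R$ misses $\Om\cup\Om^*$, so $x\notin\Om\cup\Om^*$. In that case, if the domains are strictly convex, $R$ meets each closure in a single point, and again $\sigma(x_j)\to0$.
\end{proof}

We finish with the three examples promised in the introduction.

First take $\Om=B_\delta\times(-2,-1)$ and $\Om^*=B_1\times(1,2)$, with constant densities. By averaging we may take $u$ rotationally symmetric. The rays then lie in meridian half planes and do not cross the axis. For small $\delta$, a fixed proportion of the mass travels on rays which make a definite angle with the axis, and most of these must start inside $\Om$. If $T$ were continuous in $\Om$, then $u$ would be $C^1$ there with $|Du|=1$, and every ray would extend backwards to $\partial\Om$. So the set $\mathcal E$ has to be removed in Theorem \ref{main}(ii).

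Next take $\delta=1$, $f^*=1$ and $f=1+|s|^\alpha(t+\frac32)$. The rays are vertical, and \eqref{formula} shows that $T$ is no better than $C^\alpha$ on the axis.

Finally, with the same domains, let $w$ have compact support in $B_1$, be smooth away from $0$, and equal $\eps z_1z_2S(z)$ near $0$, where $S=\sin\log\log(1/|z|)$. We may arrange that $D^2w$ is small. Then $X$ is a bi-Lipschitz mapping of the slab $|t|\le2$ onto itself which preserves both cylinders, and $u\circ X=w+tL(v)$ defines a $C^1$ function with $|Du|=1$. Take $f^*=1$, and let $f$ be constant on each ray, with the value dictated by \eqref{balance}. As $z\to0$ we have $J=1-\eps^2S^2t^2+o(1)$. Thus $f$ is positive and continuous, with value $1$ on the axis, while \eqref{formula} shows that $T$ and $\sigma$ are discontinuous at $(0,-\frac32)$. So, in contrast with the planar theorem of \cite{FGP}, continuity of the densities is not sufficient in space.

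Our proof of Corollary \ref{quad} uses the dimension through Lemma \ref{gain}. We do not know whether Theorem \ref{main} holds in $\RR^n$ for $n\ge4$.

\end{document}
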